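\documentclass[reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\ko}{\mathcal O}
\newcommand{\kj}{\mathcal J}
\newcommand{\ks}{\mathcal S}
\newcommand{\kt}{\mathcal T}
\newcommand{\ke}{\mathcal E}
\newcommand{\PP}{\mathbb P}
\newcommand{\tes}{\tau^{es}}
\newcommand{\step}[2]{\smallskip\noindent\textbf{Step #1:} \emph{#2}\ }

\begin{document}

\title[A linear condition for irreducibility]{A Linear Condition for the
Irreducibility of Equisingular Families of Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Harris, the irreducible nodal plane curves of given degree and
genus form an irreducible family. For arbitrary singularity types $\ks_i$, the
irreducibility criteria of Greuel--Lossen--Shustin and of Keilen bound the sum
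of the \emph{squares} of the numbers of conditions which the singularities
impose. For topological types we remove the squares, on every smooth projective
surface $\Sigma$. The family $V^{irr}_{|D|}(\ks_1,\ldots,\ks_r)$ is empty or
irreducible of the expected dimension if
\[
  \sum_{i=1}^r w(\ks_i)<(1-\varepsilon)\cdot(D-K_\Sigma)^2 .
\]
Here $w(\ks)$ is roughly four times the degree of the singularity scheme, and
at most nine times the Milnor number. The error $\varepsilon$ is explicit and
tends to zero when the multiplicities are small compared with $D$. The leading
coefficient $1$ is optimal on every surface.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $D$ be a divisor on a smooth projective surface $\Sigma$. The irreducible
curves in $|D|$ with exactly $r$ singular points, of types $\ks_1,\ldots,\ks_r$,
form the equisingular family $V^{irr}=V^{irr}_{|D|}(\ks_1,\ldots,\ks_r)$. For
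nodal plane curves it is irreducible \cite{Har86}, while for Zariski's sextics
with six cusps it is not. One therefore looks for numerical conditions which
force irreducibility.

Keilen \cite{Kei03} treated certain surfaces of Picard number one, products of
curves and ruled surfaces. His condition is
\begin{equation}\label{eq:keilen}
  \sum_{i=1}^r\deg\big(X(\ks_i)\big)^2<\gamma\cdot(D-K_\Sigma)^2 ,
\end{equation}
and in \cite{Kei05} he replaced $\deg X(\ks_i)$ by $\tes(\ks_i)+2$. The
strongest published general criterion known to us concerns plane curves of
degree $d$ and is due to Greuel, Lossen and Shustin \cite{GLS00}. It requires
$\tes(\ks_i)\le\frac25d-1$ and
\begin{equation}\label{eq:gls}
  \tfrac{25}{2}\,\#(\text{nodes})+18\,\#(\text{cusps})
  +\tfrac{10}{9}\sum_{\tes(\ks_i)\ge3}\big(\tes(\ks_i)+2\big)^2<d^2 .
\end{equation}
The survey \cite{GLS06} asks whether such conditions have the right order of
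magnitude.

For topological types they do not. The condition which we obtain
(Theorem~\ref{thm:main}) is valid on every surface and reads
\begin{equation}\label{eq:new}
  9\,\#(\text{nodes})+17\,\#(\text{cusps})+\tfrac12\sum_q(2m_q+1)^2
  <(1-\varepsilon)\cdot(D-K_\Sigma)^2 .
\end{equation}
Here $m_q$ runs through the multiplicities in the resolutions of the remaining
singular points, and $\varepsilon=O(m/d)$ if $D=dH$ and $m$ is the largest
multiplicity. Every type has a smaller weight in \eqref{eq:new} than in
\eqref{eq:gls}. Moreover, \eqref{eq:new} follows from either of
\begin{equation}\label{eq:linear}
  \sum_{i=1}^r\deg X(\ks_i)<\tfrac{2(1-\varepsilon)}{9}\cdot(D-K_\Sigma)^2,
  \qquad
  \sum_{i=1}^r\tes(\ks_i)<\tfrac{1-\varepsilon}{9}\cdot(D-K_\Sigma)^2 .
\end{equation}
On no surface can $1-\varepsilon$ in \eqref{eq:new} be replaced by a constant
larger than $1$ (Theorem~\ref{thm:sharp}).

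The rest of this section fixes the notation and recalls known facts.
Section~\ref{sec:main} states the results and derives them from the lemmata of
Sections~\ref{sec:count} and~\ref{sec:tech}.

\subsection{General Assumptions and Notations}
We work over $\mathbb C$. Singularity types are topological unless otherwise
stated, and $r\ge1$. The divisor
\[
  A=D-K_\Sigma
\]
is assumed to be ample, so that $h^1(\Sigma,D)=0$. We write $i_z$ for the
intersection multiplicity at $z$ and $x_+=\max\{x,0\}$. A curve germ and its
equation are denoted by the same letter. The \emph{positive cone} of a surface
consists of the real classes with positive square and positive degree.

\subsection{Singularity Types and Singularity Schemes}
The \emph{cluster} $\kt$ of a reduced curve $C\in|D|$ consists of its singular
points, the \emph{roots}, and of the infinitely near points at which the
reduced total transform of $C$ does not have normal crossings. A point is
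\emph{satellite} if it lies on two exceptional curves, and \emph{free}
otherwise. We write $p\to q$ if $p$ lies on the strict transform of the
exceptional curve of $q$. The multiplicity at $q$ of the strict transform of a
divisor $\Theta$ is $m_q(\Theta)$, and $m_q=m_q(C)$.

Let $\pi:Y\to\Sigma$ be the blow-up of $\kt$. Strict transforms on $Y$ carry a
tilde. The exceptional curve of $q$ has total transform $E_q^*$ and strict
transform $E_q$, and
\[
  E_q=E_q^*-\sum_{p\to q}E_p^*,\qquad
  K_Y=\pi^*K_\Sigma+\sum_qE_q^*,\qquad
  \widetilde C=\pi^*C-\sum_qm_qE_q^* .
\]
The \emph{singularity scheme} $X=X(C)$ has the ideal sheaf
$\kj_X=\pi_*\ko_Y(-\sum m_qE_q^*)$. Both $R^1\pi_*\ko_Y(K_Y)$ and
$R^1\pi_*\ko_Y(\widetilde C)$ vanish, so that
$H^1(\Sigma,\kj_X(D))=H^1(Y,\widetilde C)$. For a single type $\ks$ one has
(cf.~\cite{GLS00} and \cite[II.2]{GLS07})
\[
  \deg X(\ks)=\sum_q\tfrac{m_q(m_q+1)}2,\qquad
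  \tes(\ks)=\deg X(\ks)-\#(\text{free points})-1\le\mu(\ks).
\]
We define the \emph{weight} of $\ks$ by
\[
  w(A_1)=9,\qquad w(A_2)=17,\qquad
  w(\ks)=\tfrac12\sum_q(2m_q+1)^2\ \text{ otherwise}.
\]
Then
\begin{equation}\label{eq:weights}
  \sum_q(m_q+1)^2\le w(\ks)\le\tfrac92\deg X(\ks)
  \qquad\text{and}\qquad w(\ks)\le9\,\tes(\ks).
\end{equation}
Only the last inequality needs an argument. For $\ks\ne A_1,A_2$ it says that
\[
  \sum_q(5m_q^2+5m_q-1)\ge18\cdot\big(\#(\text{free points})+1\big).
\]
The summand is $9$ for $m_q=1$, is $29$ for $m_q=2$, and is at least $59$
otherwise. A free point of multiplicity one is followed by a satellite point,
and the two together give $18$. The root has to supply $36$. If it is a double
point, then $\ks=A_k$ with $k\ge3$, and the second double point makes up the
missing~$7$.

\subsection{Equisingular Families}\label{subsec:families}
The numbered clusters with the same proximity relations as $\kt$ form a smooth
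irreducible variety $B$, over which the schemes $X_b$ form a flat family
(cf.~\cite{KP11}). It is a tower of smooth fibrations, the points being added
in any order compatible with the tree structure. A root contributes two
parameters, any other free point one, and a satellite point none.

The pairs $(b,C)\in B\times|D|$ with $X_b\subset C$ form the zero scheme of a
section of a vector bundle of rank $\deg X$. Let $W$ be the open part where
$\pi^*C-\sum m_qE_q^*$ is smooth, connected and transversal to the exceptional
divisor. The projection $W\to V^{irr}$ is surjective with finite fibres. Every
component of $W$ has at least the \emph{expected dimension}
\begin{equation}\label{eq:expdim}
  \dim|D|+\dim B-\deg X=\dim|D|-\sum_i\tes(\ks_i).
\end{equation}

\subsection{Two Known Results}\label{subsec:known}
If $M$ is a big and nef $\mathbb Q$-divisor on a smooth projective surface $Y$,
then $H^i(Y,K_Y+\lceil M\rceil)=0$ for $i>0$. No normal crossing assumption is
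needed on a surface \cite{Sak84}.

Let $\Gamma\subset\Sigma$ be an irreducible curve of geometric genus $g$. The
irreducible curves with the same numerical class and the same geometric genus
depend on at most
\[
  d(\Gamma)=\begin{cases}
    0,&\text{if }\Gamma^2<0,\\
    g+(-1-K_\Sigma.\Gamma)_+,&\text{if }\Gamma^2\ge0
  \end{cases}
\]
parameters. Indeed, by Arbarello and Cornalba (cf.~\cite[Section 2.2]{DS17})
the dimension of such a family is bounded by $h^0$ of a line bundle of degree
at most $2g-2-K_\Sigma.\Gamma$ on the normalisation of its general member.

\section{The Main Results}\label{sec:main}

\subsection{Arbitrary Surfaces}

\begin{theorem}\label{thm:main}
Let $\Sigma$ be a smooth projective surface and let $D$ be a divisor such that
$D-K_\Sigma$ is ample. Let $\lambda$ be a real number with
\begin{equation}\label{eq:lambda}
  \max\{K_\Sigma.\Gamma+2,\,1\}\le\lambda\cdot(D-K_\Sigma).\Gamma
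  \quad\text{for all irreducible curves }\Gamma\subset\Sigma .
\end{equation}
Let $\ks_1,\ldots,\ks_r$ be topological singularity types of multiplicity at
most $m$.

Suppose that
\begin{equation}\label{eq:main}
  \sum_{i=1}^rw(\ks_i)<(1-10\lambda m)\cdot(D-K_\Sigma)^2 .
\end{equation}

Then $V^{irr}_{|D|}(\ks_1,\ldots,\ks_r)$, if non-empty, is irreducible of the
expected dimension, and its general member $C$ satisfies
$h^1(\Sigma,\kj_{X(C)}(D))=0$.
\end{theorem}

If $H$ is ample, $cH\pm K_\Sigma$ are nef and $D=dH$ with $d>c$, then we may
take $\lambda=\frac{c+2}{d-c}$. A type of multiplicity $m$ has
$2m^2\le w\le9\tes$. Hence \eqref{eq:weights} gives the following.

\begin{corollary}
Let $H$ be an ample divisor on $\Sigma$. For $d\gg0$ the family
$V^{irr}_{|dH|}(\ks_1,\ldots,\ks_r)$ is empty or irreducible of the expected
dimension whenever
\[
  \sum_{i=1}^r\tes(\ks_i)\le\gamma\cdot d^2H^2 .
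\]
Here $\gamma>0$ depends only on $\Sigma$ and $H$. If the multiplicities are
$o(d)$, then any $\gamma<\frac19$ will do.\qed
\end{corollary}

In $\PP^3$ we need no assumption on the Picard number.

\begin{corollary}
Let $\Sigma\subset\PP^3$ be a smooth surface of degree $n\ge4$ with plane
section $H$, and let $d>n-4$. The conclusion of Theorem~\ref{thm:main} holds
for $D=dH$ if
\[
  \sum_{i=1}^rw(\ks_i)<n\cdot(d+4-n)\cdot\big(d+4-n-10m(n-2)\big).
\]
\end{corollary}

\subsection{The Projective Plane}
In the plane we may take $\lambda=\frac1{d+3}$. In addition, the loss caused by
large multiplicities is at most a factor of two.

\begin{theorem}\label{thm:plane}
The conclusion of Theorem~\ref{thm:main} holds for plane curves of degree $d$
if
\[
  \sum_{i=1}^rw(\ks_i)<\max\big\{\tfrac12,\;1-\tfrac{10m}{d+3}\big\}\cdot(d+3)^2 .
\]
In particular, $\sum\tes(\ks_i)<\frac1{18}(d+3)^2$ is always sufficient.
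\end{theorem}

\subsection{Optimality}

\begin{theorem}\label{thm:sharp}
Let $H$ be a very ample divisor on $\Sigma$ and let $\varepsilon>0$. There are
a topological type $\ks$ and pairs $(d,r)$ with arbitrarily large $d$ such that
\[
  4r\cdot\deg X(\ks)<r\cdot w(\ks)<(1+\varepsilon)\cdot(dH-K_\Sigma)^2
\]
and such that $V^{irr}_{|dH|}(r\ks)$ has a component of the expected dimension
and a component of larger dimension.
\end{theorem}

\subsection{The Proofs}
The outer frame is the one of \cite{Kei03}, which goes back to Chiantini and
Ciliberto \cite{CC99} and to Greuel, Lossen and Shustin. The part of $W$ where
$h^1(\kj_X(D))=0$ is irreducible. At any other point the cluster meets a small
curve $N$, and one compares the number $P$ of conditions which this imposes
with a cohomology group. We find $N$ by Sakai's version of Reider's method
\cite{Sak90}, which uses the Zariski decomposition.

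The whole group $H^1(\kj_X(D))$ is too large for a linear bound. We keep only
the obstructions $\Xi$ which remain when the infinitely near points off $N$ are
allowed to move. They are polar parts of $2$-forms whose zero curves have to
follow the cluster (Lemma~\ref{lem:admissible}). We filter them by their polar
divisors in finitely many \emph{steps}. The \emph{cost} of a step is the number
of parameters which it contributes, and the total cost is estimated at one
singular point at a time.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:reg} it is enough to exclude a component $W^*$ of $W$ on
which $h^1(\kj_X(D))$ is everywhere positive. Put $\theta=1-10\lambda m>0$.
Lemma~\ref{lem:divisor} assigns a reduced curve $N$ to every point of $W^*$,
and the associated number $P=\sum_zP_z$ of Section~\ref{sec:count} is positive.
By Lemma~\ref{lem:count} and \eqref{eq:total}, there is a point of $W^*$ at
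which the total cost of the steps is at least $P$.

Since $\theta+2\lambda m\le1-\lambda$, Lemma~\ref{lem:cost} shows that every
step of positive cost costs strictly less than
\[
  \theta\sum_z(x_z-\nu_z)+2\lambda m\sum_z\big(\tfrac1m\kappa_z(\Gamma)-\nu_z\big).
\]
By Lemmata~\ref{lem:local} and~\ref{lem:error}, the total cost is therefore
strictly less than $(\theta+10\lambda m)P=P$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:plane}]
It remains to treat the factor $\frac12$. We argue as before with
$\theta=\frac12$. By the last assertion of Lemma~\ref{lem:cost}, a step of
positive cost costs less than $\sum_z(x_z-\nu_z)$. So by Lemma~\ref{lem:local}
the total cost is less than $P$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
As in Zariski's example and its generalisations (cf.~\cite{GLS00}), we place
the singular points at a complete intersection. Choose $m\ge3$, a rational
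number $\frac12<\beta<\frac9{16}$ and then $n$ such that
\[
  2\beta\big(1+\tfrac1{2m}\big)^2<1+\varepsilon
  \qquad\text{and}\qquad(2\beta-1)^2>\tfrac{2\beta}n .
\]
Let $\ks$ be the type of $y^m+x^{mn}$. Its cluster consists of $n$ free points
of multiplicity $m$, and its singularity scheme has the ideal $(y,x^n)^m$. Take
large integers $a$ and $e$ with $b:=na=\beta e$, and put $d=me$ and $r=eaH^2$.
Then $r\,w(\ks)=2\beta(1+\frac1{2m})^2d^2H^2$, which gives the stated
inequalities.

Suppose that $\kj$ is the ideal sheaf of $r$ such schemes and that $\kj(dH)$ is
globally generated. Then a general section defines a member of $V^{irr}$, by
Bertini's theorem on the blow-up and because
$\widetilde C^2=(1-\beta)d^2H^2>0$.

\step{1}{A family of too large dimension.}
Let $F\in|eH|$ and $G\in|aH|$ meet transversally, and put $\kj=(F,G^n)^m$.
There is an exact sequence
\begin{equation}\label{eq:res}
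  0\to\bigoplus_{i=1}^m\ko\big(-ie-(m+1-i)b\big)
  \to\bigoplus_{i=0}^m\ko\big(-ie-(m-i)b\big)\to\kj\to0 .
\end{equation}
Thus $\kj(dH)$ is globally generated. The groups $H^2$ of the summands $i=m$
and $i=m-1$ on the left give
\[
  h^1\big(\kj(dH)\big)\ge\tfrac{H^2}2\big(b^2+(2b-e)^2\big)-O(e).
\]
For fixed $G$, the cluster determines $F$ up to scalars and multiples of $G^n$.
So these clusters depend on $\frac{H^2}2(2eb-b^2)+O(e)$ parameters, whereas
$\dim B=H^2eb(1+\frac1n)$. The dimension of our family exceeds
\eqref{eq:expdim} by at least
\[
  \tfrac{H^2}2\,e^2\big((2\beta-1)^2-\tfrac{2\beta}n\big)-O(e)>0 .
\]

\step{2}{A component of the expected dimension.}
Repeat the construction with degrees $a'$ and $e'=b'=na'$, where $a'$ is
minimal with $e'a'\ge ea$. Then $e'=\sqrt\beta\,e+O(1)$, and
$(m+1)\sqrt\beta<m$. By \eqref{eq:res} and Serre vanishing, the twists of the
new ideal sheaf by $d-2$, $d-1$ and $d$ have no higher cohomology. This remains
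true if we keep only $r$ of the points. The resulting sheaf $\kj'(dH)$ is
globally generated by Castelnuovo--Mumford regularity, and $h^1(\kj'(dH))=0$.
Now apply Lemma~\ref{lem:reg}.
\end{proof}

\subsection{Some Remarks}
Theorem~\ref{thm:sharp} determines the best leading coefficient for the weight
$w$. It does not say that $w(\ks)$ is best possible for each single type. For
multiplicities of size $o(d)$, the best coefficients in \eqref{eq:linear} lie
between $\frac29$ and $\frac14$, respectively between $\frac19$ and $\frac14$.
We have not determined them. For small $D$, the error term in \eqref{eq:main}
may outweigh the gain over \eqref{eq:keilen} and \eqref{eq:gls}.

Unlike \cite{Kei03}, we exclude analytical types, and this cannot be avoided.
Let $m\ge3$ and $j=4m+1$, let $a$ be large and even, and put $e=\frac{ja}2$ and
$d=me$. Take general ternary forms $F,G,Q$ of degrees $e,a,d-2e$. The plane
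curve $F^m+G^jQ$ has exactly $ea$ singular points, all analytically equivalent
to $y^m+x^j$. They are unibranch, so the curve is irreducible. For fixed $G$
the polynomial determines $F$ up to a root of unity, so these curves depend on
at least $\frac12e^2(1+(m-2)^2)-O(e)$ parameters. This exceeds
$\dim|D|-\sum\tau$ by at least $e^2\big(\frac12-\frac{2(m-1)}j\big)-O(e)>0$,
although $\sum\tau<\frac2md^2$.

\section{Counting Parameters}\label{sec:count}

The first lemma is the topological case of \cite[Theorem 3.1]{Kei03}.

\begin{lemma}\label{lem:reg}
The open subset of $W$ where $h^1(\Sigma,\kj_X(D))=0$ is empty or irreducible
of the expected dimension.
\end{lemma}

\begin{proof}
It is open in a projective bundle with fibres of dimension $\dim|D|-\deg X$
over an open subset of $B$.
\end{proof}

Let $(b,C)\in W$ and let $N\subset\Sigma$ be a reduced curve. We call $q\in\kt$
\emph{pinned} if $m_q(N)>0$. The predecessors of a pinned point are pinned. For
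a root $z\in N$, let $j_z\ge1$ be the number of pinned free points over $z$,
including $z$. Put
\[
  P_z=\begin{cases}j_z,&\text{if $N$ is smooth at $z$},\\
  j_z+1,&\text{otherwise},\end{cases}
  \qquad P=\sum_{z}P_z .
\]
Let $B'\subset B$ consist of the clusters in which the pinned points of $b$
keep their position. It is smooth of codimension $\sum_z(j_z+1)$.
Differentiating the equations of $W$ along $B'$ gives a map
\[
  T_bB'\longrightarrow H^0\big(\ko_X(D)\big)\longrightarrow H^1\big(\Sigma,\kj_X(D)\big).
\]
We denote by $\Xi\subseteq H^1(\Sigma,\kj_X(D))^*$ the annihilator of its
image.

\begin{lemma}\label{lem:count}
Let $W^*$ be an irreducible component of $W$, and suppose that a reduced curve
$N$ has been assigned to each of its points. Then at some point of $W^*$
\[
  P\le\dim\Xi+\sum_{\Gamma\subseteq N}d(\Gamma),
\]
where $\Gamma$ runs through the irreducible components of $N$.
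\end{lemma}

\begin{proof}
Consider the following data: the numerical classes and geometric genera of the
components of $N$, the labels of the pinned points, and the labels of the roots
at which $N$ is singular. There are only countably many possibilities, so one
of them occurs on a Zariski dense subset of $W^*$. Let $(b,C)$ be in this
subset, and let $s$ be the number of roots which are smooth points of $N$.

A fixed reduced curve has finitely many singular points, and finitely many
infinitely near points of each order over a given point. So the clusters formed
by the pinned points lie in a variety of dimension at most $s+\sum d(\Gamma)$.
By density this holds on all of $W^*$. Hence
\[
  \dim_{(b,C)}\big(W\cap(B'\times|D|)\big)\ge
  \dim|D|+\dim B-\deg X-s-\sum d(\Gamma).
\]
The Zariski tangent space of this intersection is the kernel of the map
$T_C|D|\oplus T_bB'\to H^0(\ko_X(D))$. As $h^1(\Sigma,D)=0$, the cokernel is
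dual to $\Xi$, and the kernel has dimension $\dim|D|+\dim B'-\deg X+\dim\Xi$.
Since $\dim B-\dim B'-s=P$, the claim follows.
\end{proof}

\section{The Technical Details}\label{sec:tech}

Throughout this section $(b,C)\in W$ is fixed. We begin with some notation at a
root $z$.

The \emph{path} of an exceptional curve $E=E_p$ over $z$ is the chain of points
from $z$ to $p$. We call $E$ \emph{plain} if its path has no satellite point. A
free point $q\ne z$ lies on exactly one exceptional curve, which is said to
\emph{carry} $q$. A smooth germ passes through no satellite point, so it can
pass through a free point carried by $E$ only if $E$ is plain.

Let $o_E$ be the coefficient of $E$ in $E_z^*$, and let $o_E\,e_q(E)$ be its
coefficient in $E_q^*$. Then $e_z(E)=1$, and $e_q(E)$ is non-increasing along
the path and zero off the path. For a germ $\Theta$ of a real divisor put
\begin{gather*}
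  v_E(\Theta)=\frac{\operatorname{ord}_E\Theta}{o_E}=\sum_qe_q(E)\,m_q(\Theta),\\
  L(E)=\sum_qe_q(E),\qquad \ell(E)=\sum_{q\text{ free}}e_q(E).
\end{gather*}
We shall use three facts.
\begin{itemize}
\item[(E1)] $L(E)<\ell(E)+1$, because
$\sum_qE_q=E_z^*-\sum_{q\text{ satellite}}E_q^*$. If $E$ is plain, then
$e_q(E)=1$ along the path and $L(E)=\ell(E)$.
\item[(E2)] The form $a\,dx\wedge dy/F$ has no pole along $E$ if and only if
$v_E(F)-v_E(a)\le L(E)$.
\item[(E3)] If $E'$ carries a free point $p$ of the path of $E$, then
$e_q(E)=e_q(E')$ for all $q$ before $p$. So $v_E\ge v_{E'}$ on effective germs,
with equality for germs which do not pass through $p$.
\end{itemize}

Let $\ke$ be any set of exceptional curves over $z$, and let $\Theta$ be
effective. The intersection form on the exceptional curves is negative
definite, so there is a unique real divisor
\[
  \widehat\Theta=\widetilde\Theta+\sum_{E\notin\ke}y_EE
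  =\pi^*\Theta-\sum_q\rho_q(\Theta)E_q^*
\]
with $\widehat\Theta.E=0$ for all $E\notin\ke$, and it is effective. Put
$p_E(\Theta)=o_E\,\widehat\Theta.E\ge0$ for $E\in\ke$. Intersecting with
$E_q^*$, respectively comparing coefficients, gives
\begin{equation}\label{eq:rho}
  \rho_q=\sum_{E\in\ke}e_q(E)\,p_E,\qquad
  v_E=\sum_qe_q(E)\,\rho_q\quad(E\in\ke),
\end{equation}
and $\sum_Ep_E(\Theta)=\rho_z(\Theta)\le m_z(\Theta)$. We define
\begin{equation}\label{eq:form}
  \langle\Theta,\Theta'\rangle_z=\sum_q\rho_q(\Theta)\rho_q(\Theta')
  =\sum_{E\in\ke}v_E(\Theta)\,p_E(\Theta').
\end{equation}
If $\Theta$ and $\Theta'$ have no common branch, then
\begin{equation}\label{eq:noether}
  i_z(\Theta,\Theta')=\pi^*\Theta.\widehat{\Theta'}\ge\langle\Theta,\Theta'\rangle_z .
\end{equation}

\medskip
From now on we assume that
\begin{equation}\label{eq:hyp}
  h^1(Y,\widetilde C)>0\qquad\text{and}\qquad
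  \sum_iw(\ks_i)<\theta A^2\quad\text{for some }0<\theta\le1 .
\end{equation}
Put $M=\widetilde C-K_Y$. By \eqref{eq:weights} we have
$M^2=A^2-\sum(m_q+1)^2>0$, and $M.\pi^*A>0$. So $M$ is big. Let $M=M_++M_-$ be
its Zariski decomposition. By Subsection~\ref{subsec:known}, the divisor
$\widetilde C-\lfloor M_-\rfloor$ has no higher cohomology. By duality on
$\lfloor M_-\rfloor$, we may therefore identify $H^1(Y,\widetilde C)^*$ with
the space of \emph{polar parts}
\[
  \eta\in H^0\big(Y,\ko_Y(\lfloor M_-\rfloor-M)/\ko_Y(-M)\big).
\]
Let $\Delta_Y\le\lfloor M_-\rfloor$ be the smallest effective divisor which
bounds the poles of all $\eta$. Write
\[
  \Delta_Y=\pi^*\Delta-\sum_qn_qE_q^*,\qquad N=\Delta_{red}.
\]
The notation of Section~\ref{sec:count} will refer to this curve $N$. Except in
the proof of Lemma~\ref{lem:error}, we take for $\ke$ the set of exceptional
curves which are not components of $\Delta_Y$. Put $c_z=1$ if $z$ is a node or
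a cusp with $n_z=1$, and $c_z=\frac12$ otherwise. Finally, let
\[
  \kappa_z(\Gamma)=\sum_{q\text{ over }z}m_q\,m_q(\Gamma),\qquad
  \kappa(\Gamma)=\sum_z\kappa_z(\Gamma).
\]

\begin{lemma}\label{lem:divisor}
Under the assumption \eqref{eq:hyp} the following hold.
\begin{itemize}
\item[(a)] $N$ passes through a root and does not contain $C$.
\item[(b)] If $\Gamma$ is a component of $N$ with $\Gamma^2\ge0$, then
$A.\Gamma\le2\kappa(\Gamma)$.
\item[(c)] There is a real divisor $R=\sum_{\Gamma\subseteq N}R_\Gamma\Gamma$,
whose coefficients are positive and linearly independent over $\mathbb Q$, such
that
\[
  R.\Gamma<\theta\sum_zc_z\langle R,\Gamma\rangle_z
  \quad\text{for all components $\Gamma$ of $N$}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
\step{1}{$A-2\Delta$ lies in the positive cone.}
By the minimality of $\Delta_Y$, the bundle $\ko_Y(\Delta_Y-M)$ has a non-zero
section on every component $Z$ of $\Delta_Y$. Hence
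\begin{equation}\label{eq:reider}
  (M-\Delta_Y).Z\le0 .
\end{equation}
It follows that $(M-2\Delta_Y)^2\ge M^2>0$. Also
$(M-2\Delta_Y).M_+=M_+^2>0$. So $M-2\Delta_Y$ lies in the positive cone, and so
does its image $A-2\Delta$.

\step{2}{If $E_q^*$ meets $\Delta_Y$, then $n_q\ge1$. Otherwise $n_q=0$.}
The second assertion is clear, as $n_q=\Delta_Y.E_q^*$. For the first we use
descending induction on $q$. If $E_q\not\subseteq\Delta_Y$, then
$n_q=\Delta_Y.E_q+\sum_{p\to q}n_p$, and one of these non-negative terms is
positive. If $E_q\subseteq\Delta_Y$, then $n_p\ge1$ for all $p\to q$, and
\eqref{eq:reider} reads
\begin{equation}\label{eq:prox}
  n_q-1\ge\sum_{p\to q}(n_p-1)+\widetilde C.E_q\ge0 .
\end{equation}
Since $\Delta_Y\ne0$ is effective and all $n_q\ge0$, we also see that
$\Delta\ne0$.

\step{3}{Every real divisor $\Theta\ge0$, $\Theta\ne0$, with support in $N$
satisfies $\Theta^2<\theta\sum_zc_z\langle\Theta,\Theta\rangle_z$.}
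Put $a_q=m_q+1-n_q$, and put $c_q=\theta c_z$ for $q$ over $z$ (in this step
$c_q$ denotes this number also for $q=z$). Let $Q$ be the set of points with
$n_q\ge1$ and $a_q\ge1$. We claim that
\begin{equation}\label{eq:budget}
  \sum_{q\in Q}\frac{(a_q+c_qn_q)^2}{c_q}\le\frac1\theta\sum_iw(\ks_i)<A^2 .
\end{equation}
Over a node or cusp with $n_z=1$, the summand is at most $(m_q+1)^2/\theta$,
which gives $9/\theta$ and $17/\theta$. Over any other root it is at most
$(2m_q+2-n_q)^2/2\theta\le(2m_q+1)^2/2\theta$. For a node or cusp with
$n_z\ge2$ this gives at most $8/\theta$ and $17/\theta$, and for $n_z=0$ there
is no summand. This proves \eqref{eq:budget}.

Equip $\operatorname{NS}(\Sigma)_{\mathbb R}\oplus\mathbb R^Q$ with the form
$(\alpha,y)^2=\alpha^2-\sum c_qy_q^2$. By the Hodge index theorem it has
exactly one positive eigenvalue. Put
\[
  \mathbf a=\big(A-\Delta,(a_q/c_q)_q\big),\qquad
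  \mathbf d=\big(\Delta,(n_q)_q\big),\qquad
  \mathbf t=\big(\Theta,(\rho_q(\Theta))_q\big).
\]
The divisor $\widehat\Theta$ is effective with support in $\Delta_Y$. So
$\rho_q(\Theta)=0$ if $n_q=0$, and for $q\notin Q$ we have $a_qn_q\le0$ and
$a_q\rho_q(\Theta)\le0$. Hence \eqref{eq:reider} yields
\[
  \mathbf a.\mathbf d\le(M-\Delta_Y).\Delta_Y\le0,\qquad
  \mathbf a.\mathbf t\le(M-\Delta_Y).\widehat\Theta\le0 .
\]
By \eqref{eq:budget} we get
$(\mathbf a-\mathbf d)^2\ge(\mathbf a+\mathbf d)^2>0$. By Step~1 both vectors
$\mathbf a\pm\mathbf d$ have positive product with $(A,0)$. So they lie in the
positive cone, and so does $\mathbf a$. As $\mathbf t.(A,0)>0$ and
$\mathbf a.\mathbf t\le0$, we must have $\mathbf t^2<0$. This implies the
claim.

\step{4}{Conclusion.}
Consider the bilinear form
$\Phi(\Theta,\Theta')=\Theta.\Theta'-\theta\sum_zc_z\langle\Theta,\Theta'\rangle_z$.
Let $R$ maximise $\Phi(R,R)$ on the simplex spanned by the components of $N$.
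Then $\Phi(R,\Gamma)\le\Phi(R,R)<0$ for all $\Gamma$. A small perturbation of
$R$ gives (c).

For $Z=\widetilde\Gamma$, Step~2 and \eqref{eq:reider} give
$(A-\Delta).\Gamma\le\kappa(\Gamma)$. If $\Gamma$ is nef, then
$(A-2\Delta).\Gamma\ge0$ by Step~1, and (b) follows. If $N$ contained no root,
we would get $\Delta^2\ge A.\Delta>0$, contrary to Step~3.

Finally, $C$ is singular, so $C.(C+K_\Sigma)\ge0$. Adding $C.A>0$ gives
$C^2>0$. If $C\le\Delta$, then $0<C.(A-2\Delta)\le-C.(C+K_\Sigma)$, which is
impossible.
\end{proof}

Let $z\in N$ be a root. Consider a germ $\omega=a\,dx\wedge dy/F$ at $z$, where
$a$ is holomorphic and $F$ is supported in $N$. We call $\omega$
\emph{admissible} if the following hold.
\begin{itemize}
\item[(A1)] $\omega$ has no pole along any $E\in\ke$.
\item[(A2)] If $\omega$ has a pole along an exceptional curve $E$, then the
curve $a=0$ passes through every unpinned free point of $\kt$ carried by $E$,
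and through every point of $\widetilde C\cap E$.
\end{itemize}
Let $f$ be the section defining $\widetilde C$. Since $R^1\pi_*\ko_Y(K_Y)=0$,
the polar part $f\eta$ is represented near $\pi^{-1}(z)$ by a meromorphic
$2$-form $\omega_z(\eta)$, which is unique up to holomorphic forms. By
Lemma~\ref{lem:divisor}\,(a), $f\eta$ and $\eta$ have the same poles.

\begin{lemma}\label{lem:admissible}
If $\eta\in\Xi$, then $\omega=\omega_z(\eta)$ is admissible.
\end{lemma}

\begin{proof}
Condition (A1) holds by the choice of $\ke$. Suppose that $\omega$ has a pole
along $E$. At a point of $\widetilde C\cap E$, represent $\eta$ by a fraction
$g/h$ in lowest terms. Then $\omega=(fg+hg')/h$ for some holomorphic $g'$,
again in lowest terms. The numerator vanishes at the point but not along $E$,
and no other exceptional curve passes through the point. So the curve $a=0$
passes through it.

Now let $q$ be an unpinned free point carried by $E$. Let $\sigma:Y\to Y'$
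contract $E_q^*$. Let $C'=\sigma(\widetilde C)$ have the equation $f'$ at $q$,
and write $\sigma_*\ko_Y(\widetilde C)=\kj(C')$. Then
$H^1(Y,\widetilde C)=H^1(Y',\kj(C'))$. Choose coordinates $x,y$ at $q$ with
$E=\{x=0\}$.

For any holomorphic germ $g$, the flow of $g\,\partial_y$ preserves $E$. It
moves $q$ and the points infinitely near to $q$, none of which is pinned. So it
defines an arc in $B'$. Along this arc only the conditions imposed by $\kj$
vary, and their derivative is $\pm g\,\partial_yf'\in\ko_{Y',q}/\kj_q$. Since
$\eta\in\Xi$, the functional $\eta$ therefore factors through
$H^1(Y',\kj'(C'))$, where $\kj'_q=\kj_q+(\partial_yf')$.

On the other hand, this functional is the connecting homomorphism of the
extension
\[
  0\to\ko_Y(K_Y)\to\mathcal V\to\ko_Y(\widetilde C)\to0 ,
\]
where $\mathcal V$ is the sheaf of pairs $(\varphi,h)$ in
$\ko_Y(K_Y+\Delta_Y)\oplus\ko_Y(\widetilde C)$ such that $\varphi$ has the
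polar part $h\eta$. By Serre duality on $Y'$, the extension
$\sigma_*\mathcal V$ of $\kj(C')$ by $\ko_{Y'}(K_{Y'})$ is thus the
restriction of an extension of $\kj'(C')$. So $\partial_yf'$ lifts to a section
$(\varphi,\partial_yf')$ of $\mathcal V$ on a punctured neighbourhood of $q$.

There $\Delta_Y=kE$ for some $k$, because $q$ is not pinned. By Hartogs'
theorem, $\varphi=\beta\,dx\wedge dy/x^k$ with $\beta$ holomorphic. Write
$\omega=x^l\alpha\,dx\wedge dy/x^k$, where $l<k$ and $\alpha$ defines the
strict transform of $a=0$. As $(\omega,f')$ is a section of $\mathcal V$ as
well, we have
\[
  f'\beta\equiv x^l\alpha\,\partial_yf'\pmod{x^k}.
\]
Hence $f'(0,y)$ divides $\alpha(0,y)\,\partial_yf'(0,y)$. Since $f'(0,y)$ has a
zero of finite positive order at $y=0$, this forces $\alpha(0,0)=0$.
\end{proof}

We now build up $\Delta$ along the ray spanned by $R$. A \emph{step} is a pair
$(\Gamma,k)$, where $\Gamma$ is a component of $N$ and $k\ge1$ is at most the
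coefficient of $\Gamma$ in $\Delta$. To a step we attach
\[
  t=k/R_\Gamma\qquad\text{and}\qquad F=\min\big\{\lfloor tR\rfloor,\Delta\big\}.
\]
The times $t$ are pairwise distinct. At the step $(\Gamma,k)$ the divisor $F$
grows by exactly $\Gamma$, and $tR-F$ is effective and does not contain
$\Gamma$.

Let $\Xi_F\subseteq\Xi$ consist of those $\eta$ whose poles along
non-exceptional curves are bounded by $F$. Then $\Xi_0=0$, since for
$\eta\in\Xi_0$ the forms representing $f\eta$ are holomorphic on $\Sigma$. The
\emph{cost} of the step is $\dim\Xi_F/\Xi_{F-\Gamma}$, increased by $d(\Gamma)$
if $k=1$. Thus
\begin{equation}\label{eq:total}
  \text{total cost}=\dim\Xi+\sum_{\Gamma\subseteq N}d(\Gamma).
\end{equation}
A \emph{form for the step} at a root $z\in\Gamma$ is an admissible form
$a\,dx\wedge dy/F$ with $i_z(a,\Gamma)<\infty$. Given such a form, we put
\[
  x_z=c_z\,t\,\langle R,\Gamma\rangle_z,\qquad
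  \nu_z=i_z(a,\Gamma)+i_z(tR-F,\Gamma)\ge0 .
\]

\begin{lemma}\label{lem:cost}
Let $\lambda\le1$ satisfy \eqref{eq:lambda}. For every step of positive cost we
can choose forms at the roots $z\in\Gamma$ such that the cost is strictly less
than
\[
  \sum_z\big(\theta x_z-(1-\lambda)\nu_z+2\lambda\kappa_z(\Gamma)\big).
\]
If $\Sigma=\PP^2$, it is also strictly less than $2\sum_z(\theta x_z-\nu_z)$.
\end{lemma}

\begin{proof}
Write $I=\sum_zi_z(a,\Gamma)$. By Lemma~\ref{lem:divisor}\,(c),
\[
  F.\Gamma=tR.\Gamma-(tR-F).\Gamma<\sum_z\big(\theta x_z-i_z(tR-F,\Gamma)\big).
\]
So it suffices to bound the cost by
\begin{equation}\label{eq:cost}
  F.\Gamma-(1-\lambda)I+2\lambda\kappa(\Gamma),
\end{equation}
and in the plane by $2(F.\Gamma-I)$.

Let $G=\Xi_F/\Xi_{F-\Gamma}$. The leading coefficient of $f\eta$ along $\Gamma$
embeds $G$ into the space of sections of $\ko(K_\Sigma+F)$ on the normalisation
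of $\Gamma$. If $G\ne0$, choose the forms $\omega_z(\eta)$ for a general
$\eta\in\Xi_F$. After removing the base points over the roots, $G$ becomes a
space of sections of a line bundle of degree
\[
  \delta=(K_\Sigma+F).\Gamma-I .
\]

\step{1}{The case $k\ge2$ or $\Gamma^2<0$.}
The cost is $\dim G\le\delta+1$, which settles the claim for the plane. The
poles of any $\eta\in\Xi_F$ are bounded by $\pi^*F$, so that we also have
\[
  \dim G\le(\pi^*F-M).\widetilde\Gamma+1\le(F-A).\Gamma+2\kappa(\Gamma)+1 .
\]
Add the two bounds with the weights $1-\lambda$ and $\lambda$. Since
$(1-\lambda)K_\Sigma.\Gamma+1\le\lambda A.\Gamma$ by \eqref{eq:lambda}, we
obtain \eqref{eq:cost}.

\step{2}{The case $k=1$ and $\Gamma^2\ge0$.}
Let $g$ be the geometric genus of $\Gamma$. If $\dim G>g$, the line bundle is
non-special. Then $\dim G\le\delta+1-g$, and the cost is at most
$F.\Gamma-I+(K_\Sigma.\Gamma+1)_+$.

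If $\dim G\le g$, we choose other forms. Take an embedded resolution of
$\Gamma$ which dominates $Y$. As $R^1$ of its canonical sheaf over $\Sigma$
vanishes, there is a germ of a $2$-form at $z$ whose only pole on the
resolution is a simple one along the strict transform of $\Gamma$, with nowhere
vanishing residue. This is a form for the step. For these forms the adjunction
formula gives $2g-2\le(K_\Sigma+F).\Gamma-I$. So the cost is at most
\[
  g+d(\Gamma)\le F.\Gamma-I+\max\{K_\Sigma.\Gamma+2,1\}.
\]

In both cases \eqref{eq:cost} follows from \eqref{eq:lambda} and
Lemma~\ref{lem:divisor}\,(b). In the plane the first bound is $F.\Gamma-I$. The
second is $F.\Gamma-I+1$, and there
$F.\Gamma-I\ge2g-2-K_\Sigma.\Gamma\ge1$.
\end{proof}

It remains to add up these contributions at a fixed root $z\in N$. In the last
two lemmata the sums run over any set of steps $(\Gamma,k)$ with $z\in\Gamma$,
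with one form chosen for each step. We write $j=j_z$.

For $E\in\ke$ put $h=h(E,\Gamma)=v_E(R)/R_\Gamma$, so that $v_E(tR)=kh$. For
any real numbers $u_q$ we have
\begin{equation}\label{eq:cs}
  \sum_\Gamma\sum_{E\in\ke}\frac{p_E(\Gamma)}{h(E,\Gamma)}
  \Big(\sum_qu_qe_q(E)\Big)^2\le\sum_qu_q^2 ,
\end{equation}
and this holds for every choice of the set $\ke$. Indeed, the left hand side is
$\sum_Ep_E(R)\big(\sum_qu_qe_q(E)\big)^2/v_E(R)$. If $p_E(R)>0$, then
$\rho_q(R)>0$ along the path of $E$. By \eqref{eq:rho} and the Cauchy--Schwarz
inequality, the term of $E$ is then at most
$p_E(R)\sum_qu_q^2e_q(E)/\rho_q(R)$. Now sum over $E$ and use \eqref{eq:rho}
again.

For an exceptional curve $E$, let $\bar E$ be the curve carrying the first
unpinned free point of its path, and let $\bar E=E$ if there is no such point.
By (E3), $v_E=v_{\bar E}$ on germs supported in $N$, and $\ell(\bar E)$ is the
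sum of $e_q(E)$ over the pinned free points. Take $u_q=1$ at these points and
$u_q=0$ elsewhere, and then raise $u_z$ to $2$. This gives
\begin{equation}\label{eq:cs2}
  \sum_{\Gamma,E}p_E(\Gamma)\frac{\ell(\bar E)^2}h\le j,\qquad
  \sum_{\Gamma,E}p_E(\Gamma)\frac{(\ell(\bar E)+1)^2}h\le j+3 .
\end{equation}
We also need, for $U,h>0$, the elementary estimate
\begin{equation}\label{eq:tent}
  \sum_{k\ge1}\min\{kh,\,2U-kh\}_+\le U^2/h .
\end{equation}
In fact the sum equals $n(2U-nh)$, where $n$ is an integer nearest to $U/h$.

\begin{lemma}\label{lem:local}
$\sum_{\text{steps}}(x_z-\nu_z)_+\le P_z$.
\end{lemma}

\begin{proof}
\step{1}{The case $c_z=1$.}
By \eqref{eq:noether} we have
$x_z-\nu_z\le\langle F,\Gamma\rangle_z-i_z(a,\Gamma)$. If
$E_z\not\subseteq\Delta_Y$, then $m_z(\Delta)=n_z=1$. There is only one step,
and by \eqref{eq:form} it contributes at most
$\langle\Gamma,\Gamma\rangle_z\le j$.

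If $E_z\subseteq\Delta_Y$, then \eqref{eq:prox} shows that $z$ is a cusp, with
cluster $z,p,q$ say, that $n_p=n_q=1$, and that $E_q\not\subseteq\Delta_Y$. So
$\operatorname{ord}_{E_q}\Delta=4$, while $m_z(\Delta)\ge2$. Hence
$m_z(\Delta)=2$, the point $p$ is not pinned, and $\ke=\{E_p,E_q\}$. As
$E_z^2=-3$, we get $\langle F,\Gamma\rangle_z=\frac23m_z(F)m_z(\Gamma)$. A step
with $m_z(F)=1$ contributes at most $\frac23$. If $m_z(F)=2$, then $a(z)=0$ by
(A2), and the step contributes at most $\frac13m_z(\Gamma)$. The total is at
most $1$.

\smallskip
From now on let $c_z=\frac12$. For $E\in\ke$ put
\[
  \delta_E=2\big(v_E(F)-v_E(a)\big)-kh .
\]
Since $v_E(F)\le kh$, we have $\delta_E\le v_E(F)-2v_E(a)\le kh$. By
\eqref{eq:form} and \eqref{eq:noether},
\begin{equation}\label{eq:def}
  x_z-\nu_z\le\tfrac12\sum_{E\in\ke}p_E(\Gamma)\,\delta_E .
\end{equation}
Put $U=\ell(\bar E)$ if $\bar E$ is plain, and $U=\ell(\bar E)+1$ otherwise. We
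call $E$ \emph{critical} at the given step if
$\delta_E>\min\{kh,2U-kh\}_+$.

\step{2}{The structure of a critical curve $E$.}
We have $v_E(F)>2v_E(a)$ and $v_{\bar E}(F)-v_{\bar E}(a)>U\ge L(\bar E)$. So
the form has a pole along $\bar E$. By (A1) and (A2), $\bar E\ne E$, and $a$
passes through the first unpinned free point of the path of $E$. Let $E'$ be
the curve carrying the first free point of the path which is not on $a$, and
let $E'=E$ if there is no such point. By (A1) and (A2) there is no pole along
$E'$. By (E3), $v_E$ and $v_{E'}$ agree on $a$ and on $F$. As $a$ passes
through all free points of the path of $E'$, we have
$v_E(a)\ge\ell(E')+m_z(a)-1$. Hence
\[
  2v_E(a)<v_E(F)<v_E(a)+\ell(E')+1\le2v_E(a)+2-m_z(a).
\]
So $a$ is smooth. Therefore $\bar E$ is plain, $n:=v_E(F)$ is an integer, and
$s:=v_E(a)$ equals $\ell(E')$. We obtain
\begin{equation}\label{eq:crit}
  2s<n<2s+1,\qquad\delta_E<\min\{1,\,n+1-kh\}.
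\end{equation}
In particular $s$ is not an integer, so $E'$ is not plain.

\step{3}{Critical curves occur at no more than one step.}
Let $E$ be critical, and consider a later step with divisor $F'$ and numerator
$a'$. If $a'$ were smooth, then $v_{E'}(a')\le\ell(E')=s$, and
\[
  v_{E'}(F')-v_{E'}(a')\ge n+1-s>L(E').
\]
The later form would have a pole along $E'$. If $E'=E$, this contradicts (A1).
Otherwise $E'$ carries an unpinned free point, and (A2) is violated because
$E'$ is not plain. So $a'$ is not smooth, and by Step~2 the later step has no
critical curve.

\step{4}{The case that $N$ is smooth at $z$.}
Only one component $\Gamma$ passes through $z$. We have
$\sum_Ep_E(\Gamma)\le1$ and $h=\ell(\bar E)\in[1,j]$. If $\bar E$ is plain,
then $\sum_k(\delta_E)_+\le h+1\le2j$ by \eqref{eq:tent}, \eqref{eq:crit} and
Step~3. If $\bar E$ is not plain, then $j\ge2$ and $E$ is never critical, so
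that
\[
  \sum_k(\delta_E)_+\le h+2+(2-h)_+\le2j .
\]
By \eqref{eq:def} the total is at most $j=P_z$.

\step{5}{The case that $N$ is singular at $z$.}
Here $P_z=j+1$. By \eqref{eq:def}, \eqref{eq:tent} and \eqref{eq:cs2}, the
non-critical terms contribute at most $\frac{j+3}2\le P_z$. They contribute at
most $\frac j2$ if $\bar E$ is plain for all $E\in\ke$.

So we may assume that some step $(\Gamma,k)$ has a non-empty set
$\mathcal B$ of critical curves. Let $q_1,q_2,\ldots$ be the successive points
on the smooth curve $a$, and let $q_1,\ldots,q_i$ be the pinned ones. All
$E\in\mathcal B$ have $\bar E=E_{q_i}$ and $U=i$, and they share the integer
$n=\sum_{l\le i}m_{q_l}(F)$.

Suppose first that $n\le(i+1)^2$. We claim that
$\sum_k(\delta_E)_+\le(i+1)^2/h$ for $E\in\mathcal B$ and for this $\Gamma$. If
$h\le2i+1$, the sum is at most $i^2/h+1\le(i+1)^2/h$. If $h>2i+1$, only the
critical term can be positive, and by \eqref{eq:crit} it is at most
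$\min\{1,n+1-h\}\le n/h$. This proves the claim, and by \eqref{eq:cs2} the
total is still at most $\frac{j+3}2$.

Suppose now that $n>(i+1)^2$, so that $n\ge5$. Put
$s_0=\lfloor\frac{n-1}2\rfloor$. For $E\in\mathcal B$, the path of $E'$
consists of free points on $a$ followed by satellite points. So $e_q(E)=1$ at
all these free points except the last one. As $\lfloor s\rfloor=s_0$ by
\eqref{eq:crit}, we have $e_{q_l}(E)=1$ for $l\le s_0$. By \eqref{eq:rho},
\[
  n\ge\sum_{l\le s_0}\rho_{q_l}(F)\ge s_0\sum_{E\in\mathcal B}p_E(\Gamma).
\]
Since $n/s_0\le3$, the critical terms contribute at most $\frac32$. This
finishes the proof if all $\bar E$ are plain, or if $j\ge4$.

It remains to exclude that $j\le3$ while $Z=\bar E$ is not plain for some
$E\in\ke$. Since $a$ is smooth, (A1) and (A2) show that the form has no pole
along $Z$. Put $\alpha=v_Z(a)=\sum_{l\le i}e_{q_l}(Z)\ge1$. Both $e_{q_l}(Z)$
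and $m_{q_l}(F)$ are non-increasing in $l$. So Chebyshev's sum inequality and
(E2) give
\[
  \frac{\alpha n}i\le v_Z(F)<\alpha+\ell(Z)+1\le\alpha+4 .
\]
Hence $n\le5i-1\le(i+1)^2$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:error}
If $m_z\le m$, then
$\sum_{\text{steps}}\big(\frac1m\kappa_z(\Gamma)-\nu_z\big)_+\le5P_z$.
\end{lemma}

\begin{proof}
For a branch $\gamma$ of $C$ at $z$, let $E_\gamma$ be the exceptional curve
which its strict transform meets. In this proof $\rho_q$ and $p_E$ are formed
with respect to the set $\ke'$ of all the curves $\bar E_\gamma$. We have
$m_q(\gamma)=m_z(\gamma)\,e_q(E_\gamma)$. Therefore, by \eqref{eq:rho},
\[
  \kappa_z(\Gamma)=\sum_\gamma m_z(\gamma)\,v_{\bar E_\gamma}(\Gamma)
  \le m\sum_q\rho_q(\Gamma)=m\sum_{E\in\ke'}p_E(\Gamma)\,L(E).
\]
Together with \eqref{eq:noether} this gives
\[
  \tfrac1m\kappa_z(\Gamma)-\nu_z\le
  \sum_{E\in\ke'}p_E(\Gamma)\big(L(E)-v_E(a)-v_E(tR-F)\big).
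\]
Each $E\in\ke'$ meets $\widetilde C$ or carries an unpinned free point. If the
form has a pole along $E$, then by (A2) the curve $a$ passes through the whole
path of $E$, and the bracket is not positive. Otherwise the bracket is at most
$2L(E)-kh$ by (E2). Now $\sum_{k\ge1}(2L(E)-kh)_+\le2L(E)^2/h$, and $E=\bar E$.
By (E1) and \eqref{eq:cs2} the total is at most $2(j+3)$, which is at most $5j$
for $j\ge2$. For $j=1$ we have $\ke'=\{E_z\}$, and the first inequality in
\eqref{eq:cs2} bounds the total by $2$.
\end{proof}

\end{document}
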